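\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Law}{Law}

\title[Polylogarithmically many random differences]{Szemer\'edi's theorem in finite fields\\ with polylogarithmically many random differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $k\ge3$, prime $q\ge k$ and $\delta>0$ there is a constant $C$ with the following property. If $N=q^n$ and $D$ is a $p$-random subset of $\FF_q^n$ with $p\ge(\log N)^C/N$, then with high probability every set of density $\delta$ contains a $k$-term arithmetic progression with difference in $D$. The previous bound was $p\ge N^{-2/k+o(1)}$, and $p\gtrsim(\log N)^{k-1}/N$ is known to be necessary, so our result is best possible up to the value of $C$. The proof turns a counterexample into a solution of a sparse linear system, and then shows that such solutions have a small cover.
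\end{abstract}

\maketitle

\section{Introduction}

In 1975, Szemer\'edi~\cite{S} showed that dense sets of integers contain arbitrarily long arithmetic progressions. Ten years later, Furstenberg and Katznelson~\cite{FK} obtained the analogue in $G=\FF_q^n$, where $q\ge k$ is a fixed prime and $k$ is the length of the progression. In either setting one can ask how many random elements must be sampled before every dense set contains a $k$-AP whose difference is one of them.

Write $N$ for the size of the ambient set and $p$ for the sampling density. After work of Christ~\cite{C} and of Frantzikinakis, Lesigne and Wierdl~\cite{FLW12,FLW16}, the bound $p\ge N^{-2/k+o(1)}$ was shown to suffice by Bri\"et, Dvir and Gopi~\cite{BDG} (see also~\cite{BG}) for even $k$, and by Bri\"et and Castro-Silva~\cite{BC} for odd $k$. This bound holds in both settings. In the integers, Dahia~\cite{D} recently obtained $p\ge N^{-c/\log\log k}$ by building a small cover out of arithmetic Kakeya sets. As he explains, that approach needs at least $N^{1/2}$ samples.

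The truth is expected to be exponentially smaller. In the integers the conjectured number of samples is about $\log N$~\cite{FLW16}. In $\FF_q^n$, Altman~\cite{A} for $k=3$ and Bri\"et~\cite{B} in general showed that order $(\log N)^{k-1}$ samples are necessary. Altman and Tung~\cite{AT} improved the constant, and recorded the belief that this order of magnitude is correct.

Our main result shows that the threshold in $\FF_q^n$ is indeed polylogarithmic. Let $G_p$ be a $p$-random subset of $G$, and let $\mathcal D_k(S)$ be the set of nonzero differences of $k$-APs in $S$.

\begin{thm}\label{main}
Let $3\le k\le q$, with $q$ prime, and let $\delta>0$. There is $C=C(\delta,k,q)$ such that, if $G=\FF_q^n$, $N=q^n$ and $p\ge(\log N)^C/N$, then
\[
\PP\big(\exists\,S\subset G,\ |S|\ge\delta N:\ \mathcal D_k(S)\cap G_p=\emptyset\big)\to0
\]
as $n\to\infty$.
\end{thm}

Our argument is ineffective, and it does not give the expected exponent $k-1$. It does give the correct count of progressions. For $J\subset\FF_q$ and functions $f=(f_j)_{j\in J}$ on $G$, put
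\[
\Lambda_d(f)=\EE_{x\in G}\prod_{j\in J}f_j(x+jd).
\]

\begin{thm}\label{counting}
For every prime $q$ and $\eps>0$ there is $C$ such that the following holds. If $K\ge n^C$ and $\nu$ is the empirical measure of $K$ independent uniform elements of $G$, then with high probability
\[
\big|\EE_{d\sim\nu}\Lambda_d(f)-\EE_{d\in G}\Lambda_d(f)\big|\le\eps
\]
for all $J\subset\FF_q$ and all $1$-bounded functions $f_j\colon G\to\mathbb C$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
By~\cite{FK} and averaging over affine subspaces, there is $\gamma>0$ such that every $S$ of density $\delta$ contains $\gamma N^2$ progressions. Apply Theorem~\ref{counting} with $\eps=\gamma/2$, $J=\{0,\dots,k-1\}$, $f_j=1_S$ and $K=n^{O(1)}$. With high probability every such $S$ contains a progression whose difference is a sample, and no sample is zero. If $pN\ge2K$, we can couple so that $G_p$ contains the samples with high probability.
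\end{proof}

To see the main difficulty, suppose that $\phi\colon G\to\FF_2$ satisfies $\phi(x)+\phi(x+d)+\phi(x+2d)=0$ for every $x$ and every sample $d$. Then $\{\phi=1\}$ has no $3$-AP with a sampled difference. There are too many functions $\phi$ for a union bound, but the solutions form a vector space. Add samples one at a time for as long as some sample reduces its dimension by a proportion $\eta$. This stops after $O(\eta^{-1}\log N)$ steps, so the final space has a short description and we can take a union bound over it.

We show that every counterexample leads to a linear problem of this kind. For the first step, in Section~\ref{sec:labels}, we adapt the sated arrays from OpenAI's solution of Rokhlin's multiple mixing problem~\cite{O}, which build on Austin's sated extensions~\cite{Au}. Lemmas~\ref{square} and~\ref{sated} are versions of results in~\cite{O}, and the idea of grouping labels into finite blocks also appears there. We give full proofs, since our arrays are independent only relative to polynomials.

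That step is local, and it yields a multivalued solution. Most of the new work is global. In Section~\ref{sec:flat} we make the solution single-valued, and in Section~\ref{sec:rigid} we run the dimension argument on the variety where it lives. Both sections use self-correction in the spirit of~\cite{BLR,KKL}, and our greedy fingerprints are in the tradition of~\cite{KW}.

\section{Proof of Theorem~\ref{counting}}

Suppose that the theorem fails for some $\eps$. Changing one sample changes the largest discrepancy by at most $2/K$, so this discrepancy is concentrated. Hence it exceeds $\eps/2$ with high probability along a sequence with $n\to\infty$ and $\log K/\log n\to\infty$.

We pass to an ultraproduct along this sequence, so that $n$ is nonstandard and $\nu$ is internal. We use Loeb measures, with their Fubini theorem and countable saturation. We suppress standard parts, so an average ``is zero'' if it is infinitesimal. Implied constants are standard. Unless we say otherwise, points $x$ are uniform and directions $d$ have law $\nu$. For sets of directions, \emph{measure} refers to $\nu$ and \emph{density} to the uniform measure.

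A \emph{polynomial} is an internal map $P\colon G^m\to\mathbb R/\mathbb Z$ whose derivatives of some standard order vanish identically. Write $e(P)=e^{2\pi iP}$. A polynomial with $P(0)=0$ is specified by $n^{O(1)}$ bits~\cite{TZ}. We need the inverse theorem for the Gowers norms.

\begin{thm}[\cite{BTZ,TZ}]\label{inverse}
If $u\colon G\to\mathbb C$ is bounded and $\|u\|_{U^s}>0$, then $\EE_x u(x)e(P(x))\ne0$ for some polynomial $P$ of degree less than $s$.
\end{thm}

Call an object \emph{describable} if its Kolmogorov complexity is $n^{O(1)}$. For $c\in\FF_q$ and a polynomial $R$ on $G^2$, consider the unitary operators
\begin{equation}\label{shift}
A_du(x)=e(R(x,d))\,u(x+cd).
\end{equation}
Since $K$ is superpolynomial in $n$, the scalar and matrix Hoeffding inequalities~\cite{Tr} and a union bound let us choose $\nu$ with the following two properties.
\begin{enumerate}[(T1)]
\item The measure of every describable subset of $G$ equals its density.
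\item For any two families $A,A'$ as in \eqref{shift}, the averages of $A_d\otimes\overline{A'_d}$ over $\nu$ and over $G$ agree in operator norm.
\end{enumerate}
We use nothing else about the randomness of $\nu$.

Our probability space has a point $x$ and independent directions $d_i$, indexed by the uncountable set $[n]$. For a countable set $I$ of indices, let $\cL_I$ be generated by the internal functions of $x$ and finitely many $d_i$ with $i\in I$. Let $\cB_I\subset\cL_I$ be generated by those of the form $e(P_{\mathbf d}(x))$, where $P_{\mathbf d}$ is a polynomial of bounded degree that depends arbitrarily, but internally, on the directions. We call $\cB_I$-measurable functions \emph{structured}. The map $T_i\colon x\mapsto x+d_i$ preserves measure. We abbreviate $F\cup\{h\}$ to $Fh$.

By Theorem~\ref{inverse}, if $F$ is finite and $u$ is bounded and $\cL_F$-measurable, then $\EE[u\mid\cB_F]=0$ exactly when all Gowers norms of $u$ in the variable $x$ vanish almost surely. We then call $u$ \emph{uniform}.

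Choose a minimal $J$ for which $\EE_{d\sim\nu}\Lambda_d(f)\ne\EE_{d\in G}\Lambda_d(f)$ for some bounded $f$, and put $r=|J|$. By (T2) we have $r\ge3$, and equality holds when all $f_j$ are structured. Splitting each function into a structured and a uniform part, we may assume that one of them is uniform. The average over $G$ then vanishes by the generalised von Neumann inequality. After translating and dilating $J$, and dilating $\nu$, we have $0,1\in J$ and $1$-bounded functions with
\begin{equation}\label{witness}
f_0\text{ uniform},\qquad \EE_{d\sim\nu}\Lambda_d(f)\ne0.
\end{equation}

\begin{lemma}\label{indep}
Let $F$ be finite, $h\notin F$ and $J'\subsetneq J$. For bounded $\cL_F$-measurable $u_j$,
\[
\EE\Big[\prod_{j\in J'}T_h^ju_j\Bigm|\cB_{Fh}\Big]=\prod_{j\in J'}T_h^j\,\EE[u_j\mid\cB_F].
\]
\end{lemma}

\begin{proof}
It suffices to show that the product is uniform if one factor is. The $2^s$-th power of its $U^s$ norm is an average of $\Lambda_{d_h}$ over $s$-fold multiplicative derivatives of $(u_j)_{j\in J'}$. By minimality of $J$ we may take $d_h$ uniform in $G$, and then the average is zero by the generalised von Neumann inequality.
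\end{proof}

We now state the three main lemmas. The first attaches countably many labels to each point and matches them along lines. Give $G\times\NN$ the product with counting measure, and write its elements as $z=(x,\cdot)$. Put $\sgn w=w/|w|$ and $\sgn0=1$.

\begin{lemma}\label{labels}
There are measurable families of partial injections $S_d^j$ of $G\times\NN$, and $1$-bounded measurable functions $\phi_j$ on $G\times\NN$, for $j\in J$, with the following properties. For each $d$ the maps $S_d^j$ have a common domain, $S_d^0$ is the identity there, and $S_d^j$ adds $jd$ to the first coordinate. Let $\cT$ be the set of $(z,d)$ with $z$ in this domain, and put $t(z,d)=\prod_j\phi_j(S_d^jz)$.
\begin{enumerate}[(a)]
\item Almost everywhere, $S_h^j$ commutes with $S_d^i$ and with $(S_d^i)^{-1}$, as partial maps.
\item For $j\in\{0,1\}$, $t(z,d)$ is a Borel function of $\xi_j(S_d^jz)$ and $\beta(x,d)$. Here $\xi_j$ is measurable, $\beta$ is structured, and both take values in standard Borel spaces.
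\item $t\in L^2(\cT)$ and $\int_\cT|t|^2\,\overline{\sgn\phi_0(z)}\,f_0(x)\ne0$.
\end{enumerate}
\end{lemma}

Let $X$ be a coset of a subspace of bounded codimension, and let $D$ be a set of positive measure in a coset of the same subspace. Suppose that measurable $s_j\colon G\to\NN$ satisfy
\[
S_d^j\big(x,s_0(x)\big)=\big(x+jd,\ s_j(x+jd)\big)
\]
for all $j$ and almost all $(x,d)\in X\times D$. We then call $\{((x,s_0(x)),d):x\in X,\,d\in D\}$ a \emph{flat piece}.

\begin{lemma}\label{flat}
Countably many flat pieces cover almost all of $\cT$.
\end{lemma}

\begin{lemma}\label{rigid}
Let $\psi_j$ be bounded measurable functions on $G$, and let $D$ have positive measure. If $t(x,d)=\prod_{j\in J}\psi_j(x+jd)$ is structured on $G\times D$, then so is $1_{t\ne0}\sgn\psi_0(x)$.
\end{lemma}

We will also use the following observation. Characters are orthonormal in $L^2(\nu)$, so only finitely many have average at least $1/2$ in modulus on a given set $D$ of positive measure. Let $W(D)$ be the common kernel of those that are almost surely constant on $D$. It has bounded codimension, and Fourier expansion shows that
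\begin{equation}\label{ergodic}
u(x+c-b)=u(x)\text{ for a.e.\ }x\in G,\ b,c\in D\quad\Longrightarrow\quad u\text{ is constant on cosets of }W(D).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{counting}]
Consider a flat piece. Put $\psi_j(x)=\phi_j(x,s_j(x))$, but let $\psi_0$ vanish off $X$. By Lemma~\ref{labels}(b), on $G\times D$ the product $t$ is measurable with respect to both $\cB_h\vee\cL_\emptyset$ and $\cB_h\vee T_h\cL_\emptyset$, where $d=d_h$. These are independent given $\cB_h$ by Lemma~\ref{indep}, so $t$ is structured. By Lemma~\ref{rigid} and the uniformity of $f_0$, the integrand in Lemma~\ref{labels}(c) has integral zero over every structured subset of the piece.

If two pieces overlap, the set $\{x\in X\cap X':s_0(x)=s_0'(x)\}$ is invariant under almost all differences of elements of $D\cap D'$. So the overlap is structured by \eqref{ergodic}. By Lemma~\ref{flat}, $\cT$ is therefore a countable disjoint union of structured subsets of flat pieces. The integral over $\cT$ vanishes, which contradicts Lemma~\ref{labels}(c).
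\end{proof}

\section{Proof of Lemma~\ref{labels}}\label{sec:labels}

A \emph{line law} is a probability measure $\lambda$ on a product of standard Borel spaces indexed by $J$, under which any $r-1$ coordinates are independent. Let $H_j$ be the $L^2$ space of the $j$-th marginal, and write $\lambda(u)=\int\prod_ju_j\,d\lambda$. Let $\DD_j\colon\bigotimes_{i\ne j}H_i\to H_j$ be conditional expectation. The closure of its range is the \emph{active space} at $j$.

A \emph{character} of $\lambda$ is a tuple $e=(e_j)$ of unimodular functions whose product is constant, taken up to scalars. For a character we have
\begin{equation}\label{rankone}
\lambda(u)=\Big(\prod_ie_i\Big)\prod_{i\ne j}\int u_i\overline{e_i}\qquad\text{whenever }u_j=e_j,
\end{equation}
so each coordinate determines the others. Moreover $|\int e_j|=\prod_{i\ne j}|\int e_i|$ for all $j$, so these numbers are all $0$ or all $1$. Applying this to quotients, distinct characters are orthogonal in every coordinate. Let $u_j^e$ be the projection of $u_j$ to $\mathbb Ce_j$. If the active space at $0$ is spanned by characters, then \eqref{rankone} gives
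\begin{equation}\label{expansion}
\lambda(u)=\sum_e\prod_ju_j^e,
\end{equation}
where each product is a constant.

A \emph{square law} is the law of an array $(y_{aj})_{a,j\in J}$ that satisfies the following for every $R\subset J$ with $|R|\le r-2$, and also with rows and columns interchanged.
\begin{enumerate}[(S1)]
\item Given the rows in $R$, any $r-1$ columns are independent, and the law of each depends only on its own entries in $R$.
\item For $a\notin R$, the law of $y_{aj}$ given the rows in $R$ and all columns other than $j$ depends only on the rest of row $a$.
\end{enumerate}
In particular every row and every column has a line law.

\begin{lemma}\label{square}
At each position of a square law, the projections onto the active spaces of the row and of the column commute. Their common range is spanned by functions that are coordinates both of a row character and of a column character. Every such function extends to an array in which all rows and all columns are characters.
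\end{lemma}

\begin{proof}
Fix rows $a\ne a'$, with laws $\lambda,\lambda'$. Let $\pi$ consist of the other rows, and let $\pi_j$ be its part in column $j$. Let $M_j=M_j(\pi_j)\colon H_j\to H_j'$ be conditional expectation from $y_{aj}$ to $y_{a'j}$, given $\pi_j$. We compute
\[
\EE\Big[v(y_{a'j})\prod_{i\ne j}u_i(y_{ai})\Bigm|\pi\Big]
\]
in two ways. Using (S2) to integrate out $y_{a'j}$, and then (S1), gives $\int v\,\DD_j'(\bigotimes M_iu_i)$. Conditioning first on column $j$ and using the transpose of (S1) gives $\int v\,M_j\DD_j(\bigotimes u_i)$. Hence, and by symmetry in $a$ and $a'$,
\begin{equation}\label{intertwine}
M_j\DD_j=\DD_j'\bigotimes_{i\ne j}M_i,\qquad M_j^*\DD'_j=\DD_j\bigotimes_{i\ne j}M_i^*.
\end{equation}

Let $n_j$ act on multilinear forms by applying $M_j^*M_j$ in slot $j$. By \eqref{intertwine} we have $n_j\lambda=\prod_{i\ne j}n_i\lambda$, so $n_j^2\lambda$ does not depend on $j$. Approximating the square root by polynomials shows that $n_j\lambda$ does not depend on $j$ either. It follows that $n_j\lambda=n_j^{r-1}\lambda$, so $M_j^*M_j$ restricts to a projection on the active space of the row. This projection is almost surely constant, because $n_j\lambda$ is a function of each of the independent variables $\pi_i$ and $\pi_j$.

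The kernel of $\EE_\pi M_j^*M_j$ is the orthogonal complement of the active space of the column. So the two active projections commute, and the projection just found has as its range their intersection $Q_j$. Moreover $\DD_j$ maps $\bigotimes_{i\ne j}Q_i$ densely into $Q_j$, and the $M_j$ restrict to unitaries $Q_j\to Q_j'$ that carry $\lambda$ to $\lambda'$.

Consider the support of the law of this tuple of unitaries, in the strong topology. By \eqref{intertwine}, convergence of any $r-1$ coordinates forces convergence of the last. The projection of the support to any $r-1$ coordinates is therefore closed, and by independence it is a product set. Dividing by one element, we obtain a family of unitary symmetries of $\lambda$ on $\prod Q_j$ that contains the identity and has the same product property.

Any two operators $V,V'$ occurring in the first slot thus occur in tuples $(V,*,1,\dots,1)$ and $(V',1,*,1,\dots,1)$. The commutator of these tuples is a symmetry that is trivial in all other slots, so $V$ and $V'$ commute. Next fix $r-2$ arguments of $\lambda$, leaving the first two free. The resulting bilinear form is given by a Hilbert--Schmidt operator $B$, by pairwise independence and Bessel's inequality, and $V$ commutes with $B^*B$. These operators $B$ have no common kernel. So each $Q_j$ has an orthonormal basis of joint eigenvectors.

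For an eigenvector $e$ we have $M_j(\pi_j)e=\omega(\pi_j)e'$, with $|\omega|=1$ and $e'$ fixed. Since this conditional expectation preserves the norm,
\begin{equation}\label{split}
e(y_{aj})=\omega(\pi_j)\,e'(y_{a'j}).
\end{equation}
By independence $|e|$ is constant. A space of functions of constant modulus has dimension at most one, so the joint eigenspaces are lines. If $\lambda$ is nonzero on a tuple of eigenvectors, then their eigenvalues have product $1$. Using symmetries with only two nontrivial slots, we see that each of these eigenvectors determines the others. Thus $\lambda$ is diagonal in our bases.

The basis vectors are therefore exactly the elements of $Q_j$ whose contraction with $\lambda$ has rank one, and so they do not depend on $a'$. Taking \eqref{split} for all $a'$ shows that each is a coordinate of a column character. By transposition, $Q_j$ is also spanned by coordinates of row characters, and by \eqref{rankone} these are the same vectors. Finally, if $(e_j)$ is a character of $\lambda$ in $\prod Q_j$, then $(M_je_j)$ is a character of $\lambda'$. Its conjugate is row $a'$ of the required array.
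\end{proof}

We next construct square laws that retain \eqref{witness}. For $j\in\{0,1\}$ put
\[
p_j=\prod_{i\ne j}T_h^if_i,\qquad g_j=\EE\big[p_j\bigm|\cB_h\vee T_h^j\cL_\emptyset\big].
\]
Let $X$ be a countable tuple of functions on $G$ which includes the $f_j$ and is such that $g_j=\gamma_j(T_h^jX,\beta)$, with $\gamma_j$ Borel and $\beta$ structured. For a variable $Y$ and a finite index set $F$, let $Y_F$ be the array of the values $Y(x+\sum_{i\in F}t_id_i)$ with $t\in J^F$.

A \emph{system} consists of a countable set $I$, an $\cL_I$-measurable variable $Y$ with values in $[0,1]^\NN$ that determines $X$, and a Borel function $U$ of $Y$. Indices outside $I$ are \emph{fresh}. Put $\cZ_F=\cB_{I\cup F}\vee\sigma(U_F)$. We require the following for all fresh $F$ and fresh $h\notin F$.
\begin{enumerate}[(M1)]
\item Given $\cZ_{Fh}$, any $r-1$ of the arrays $T_h^jY_F$ are independent, with laws $T_h^j\Law(Y_F\mid\cZ_F)$.
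\item $\Law(X_F\mid\cZ_F)=\Law(X_F\mid\cB_F)$.
\end{enumerate}

\begin{lemma}\label{sated}
There is a system for which $\Law(Y_{gh}\mid\cZ_{gh})$ is almost surely a square law, where $g\ne h$ are fresh.
\end{lemma}

\begin{proof}
By Lemma~\ref{indep}, taking $Y=X$ and $U$ constant gives a system. An \emph{extension} of a system is a system with $I'\supset I$ in which $Y'$ determines $Y$ and $U'$ determines $U$. By martingale convergence, the join of a sequence of extensions is a system. Call a system \emph{sated} if no extension changes any of the laws
\[
\Law\big(T_h^jY_F\bigm|\cZ_{Fh},\ (T_h^iY_F)_{i\ne j}\big)
\]
when the conditioning data are replaced by those of the extension.

Sated systems exist by an energy increment. Norms of conditional expectations increase under extension, are bounded, and do not depend on the names of the fresh indices. At each stage list countable dense sets of test functions, and treat every listed function infinitely often. At step $m$, pass to an extension in which the norm for the current test is within $2^{-m}$ of its supremum. The join is sated.

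Fix a sated system, a set $R$ with $|R|\le r-2$, and $a\in J\setminus R$. We claim that
\begin{equation}\label{roll}
I'=I\cup\{g\},\qquad Y'=(T_g^{c-a}Y)_{c\in J},\qquad U'=\big((T_g^{c-a}U)_{c\in J},\,(T_g^{c-a}Y)_{c\in R}\big)
\end{equation}
is an extension. Property (M2) follows from the old (M2) and from (M1) in direction $g$, applied to the layers in $R\cup\{a\}$. We prove (M1) by induction on $|R|$. For $R=\emptyset$ it is the old (M1) for $Fg$.

In general, condition on $\cZ_{Fgh}$ and put $y_{cj}=T_g^cT_h^jY_F$. Fix a column $j$, and reveal its entries in the rows $c\in R$ one at a time. By induction, \eqref{roll} is an extension when $a=c$ and $R$ is replaced by the set of rows already revealed. So, by satedness, the law of $y_{cj}$ given those rows and all other columns depends only on the rest of row $c$. Hence $(y_{cj})_{c\in R}$ is independent of the other columns given their entries in $R$. Those columns are independent, and they remain so when each is conditioned on its own entries in $R$. Conditioning further on $(y_{cj})_{c\in R}$ changes nothing. This proves (M1).

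Now (S1) is (M1) for \eqref{roll}, and (S2) is satedness applied to \eqref{roll}. Interchanging $g$ and $h$ gives the transposes.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{labels}]
Take the system from Lemma~\ref{sated}. Put $\eta=\Law(Y\mid\cZ_\emptyset)$ and $\lambda_h=\Law(Y_h\mid\cZ_h)$. By (M1), $\lambda_h$ is a line law with marginals $T_h^j\eta$, and the rows and columns of the square have laws $T_g^a\lambda_h$ and $T_h^j\lambda_g$. We evaluate elements of $L^2(\eta)$ at $Y$ by martingale limits along a fixed sequence of finite partitions.

Let $\Pi_h$ project $L^2(\eta)$ onto the part of the active space of $\lambda_h$ at $0$ that is orthogonal to all characters. Lemma~\ref{square} gives $\Pi_g\Pi_h=0$. Given $\cL_I$, these projections are independent and identically distributed, so their mean has square zero. Hence $\Pi_h=0$, and \eqref{expansion} holds for $\lambda_h$.

By the same lemma, coordinates of characters of two independent lines through $x$ are proportional or orthogonal, whatever the positions of $x$ on those lines. Since $L^2(\eta)$ is separable, almost every such coordinate recurs with positive probability given $\cL_I$. We can therefore enumerate them measurably, up to scalars, by listing those that occur for countably many further fresh directions. These are the labels at $x$, padded with unused labels if necessary. For each character $e$ of the line $(x,d)$, let $S_d^j$ send the label $e_0$ at $x$ to the label $e_j$ at $x+jd$. Let $\phi_j(x,e)$ be the value at $Y(x)$ of the projection of $f_j$ to the label $e$. The last assertion of Lemma~\ref{square} gives (a).

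The number $t_e=\prod_jf_j^e$ is the value of $t$ at the character $e$. We have $\sum_e|t_e|^2\le1$, and $\EE\sum_et_e\ne0$ by \eqref{witness} and \eqref{expansion}. Conditioning on $\cZ_h$, the integral in (c) has expectation $\EE\sum_e|t_e|^2\|f_0^e\|_2>0$.

For (b), we first show that
\begin{equation}\label{critical}
\EE\big[p_j\bigm|\cZ_h\vee T_h^j\cL_I\big]=g_j\qquad(j=0,1).
\end{equation}
Put $m_h=T_h^{-j}(p_j-g_j)$. Let $w_h$ be bounded and $T_h^{-j}\cZ_h$-measurable, and let $m_g,w_g$ be the copies with $g$ in place of $h$. Then
\[
\big\|\EE[m_hw_h\mid\cL_I]\big\|_2^2=\EE\big[m_h\overline{m_g}\,w_h\overline{w_g}\big].
\]
After shifting by $T_g^jT_h^j$, property (M2) lets us replace $m_h\overline{m_g}$ by its conditional expectation on $\cB_{gh}$. This is zero: for fixed $d_g$, the function $m_g$ depends on $x$ alone, while $m_h$ is orthogonal to $\cB_h\vee\cL_\emptyset$. This proves \eqref{critical}. Consequently
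\[
t_e=\int f_j^e(y)\,\gamma_j(X(y),\beta)\,d(T_h^j\eta)(y),
\]
and we may take $\xi_j(x,e)$ to be the complex measure $f_j^e\eta$.

All these objects depend on countably many auxiliary directions. By Fubini we can fix their values so that (a), (b) and (c) hold.
\end{proof}

\section{Proof of Lemma~\ref{flat}}\label{sec:flat}

Let $\eps_0$ be a small absolute constant. A \emph{patch} is a pair $(X,D)$, where $X$ is a coset of a subspace $W$ of bounded codimension and $D$ is a set of positive measure in a coset of $W$. We require that every linear character which is nontrivial on $W$ has average at most $\eps_0$ in modulus on $D$. Every set of positive measure can be restricted to a coset on which these averages are as small as we like. Indeed, a large average gives a smaller coset on which the relative measure is larger by a fixed factor.

The \emph{edge} $(x,d)\in X\times D$ joins $x$ to the vertex $x+d$ in a disjoint copy of $X+D$. A \emph{connection} assigns to each edge, measurably, a partial injection $S_d$ of a fixed countable set. A vertex $x$ and directions $a,b,c$ determine the hexagon
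\[
x,\quad x+a,\quad x+a-b,\quad x+a-b+c,\quad x-b+c,\quad x+c.
\]
It \emph{closes} if every element that can be transported along four consecutive edges can be transported along the other two, and returns to itself. A direction is \emph{flat} if almost every hexagon using it closes. A \emph{section} chooses an element at each vertex. Its \emph{error} $\eps_d$ is the proportion of edges in direction $d$ that do not match its values.

\begin{lemma}\label{majority}
Suppose that almost every direction of a patch is flat, and that a section has $\eps_d\le\eps\le\eps_0$ for almost every $d$. It can be changed on a proportion $O(\eps)$ of the vertices so that its error vanishes in every flat direction that had $\eps_d\le\eps$.
\end{lemma}

\begin{proof}
Let $\beta(v)$ be the proportion of unmatched edges at $v$, and let $A$ average over neighbours. Then $\|\beta\|_2^2\le\eps$, so $A\beta$ and $A^2\beta$ have squared norms $O(\eps_0\eps)$.

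Each edge at $v$ predicts a value there. Two edges give the same defined prediction if the other four edges of a hexagon through them are matched. So two random edges fail to do this with probability at most $2A\beta(v)+2A^2\beta(v)$. Replace the value at each vertex by the majority prediction, if there is one. This changes only vertices with $\beta>1/2$, and the new proportions satisfy $\beta'=O(A\beta+A^2\beta)$.

If $d$ is flat and $\eps_d\le\eps$, then $\eps_d'\le5\eps$. A hexagon through an unmatched edge has another unmatched edge. Bounding the four non-parallel edges by Cauchy--Schwarz, and the opposite edge by expansion, we get
\[
\eps_d'\le O\big(\sqrt{\eps_d'}\,\|\beta'\|_2\big)+(\eps_d'+\eps_0)\eps_d'.
\]
Thus $\eps_d'=O(\eps_0\eps)\le\eps/2$. Iterate and pass to the limit.
\end{proof}

\begin{lemma}\label{straight}
Consider a connection on a patch $(X,D)$ by permutations of a finite set, with almost every direction flat. Every $D'\subset D$ of positive measure has a subset $D''$ of positive measure such that, after relabelling at each vertex, the connection is the identity on almost every edge of $X\times D''$.
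\end{lemma}

\begin{proof}
For almost all $b,c\in D$, the pair $\tau_{b,c}=(S_b^{-1}S_c,\,S_cS_b^{-1})$ covers translation by $c-b$ on the two sides and commutes with almost every $S_d$. Boundedly many of these pairs carry any subcoset of $X$ of bounded index to any parallel one. So it suffices to trivialise the connection on some patch inside $X\times D'$.

Choose such a patch and a relabelling so that the permutations $c_d(x)$ lie in a group $H$ of least possible order. We must show that $H$ is trivial. Let $Z$ be its centre. Translate so that vertices and directions lie in $W$, and let $S_d$ act on $W\times H$ by $(x,g)\mapsto(x+d,c_d(x)g)$. Take $c_d(x)$ internal, and discard a null set so that every direction is flat. We use minimality as follows.

\smallskip
$(*)$ \emph{If $a_0,a_1\colon W\to H$ satisfy $a_1(x+d)c_d(x)=c_d(x)a_0(x)$ almost everywhere, for a set of directions of positive measure, then they take values in $Z$. If this set contains $90\%$ of the directions, then they equal the same constant.}
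\smallskip

Indeed, on any smaller patch with directions in that set, expansion shows that the conjugacy class of $a_i$ is constant. After relabelling, $a_i$ is a constant whose centraliser contains every $c_d(x)$, and so it is central. The second claim follows by expansion.

\emph{Symmetries.} A \emph{symmetry} over $y\in W$ is a pair of maps $\tau_i(x,g)=(x+y,a_i(x)g)$, with an internal $Z$-valued function $w$, such that $\tau_1S_d=w(d)S_d\tau_0$ almost everywhere for \emph{every} direction $d$. Symmetries, up to null sets, form a group $\Gamma$.

A pair $\tau$ that commutes with almost every $S_d$ is a symmetry. To see this, fix any $d$. For almost every $b$, the commutator of $\tau$ with $\tau_{b,d}$ is a central constant by $(*)$, and $\tau$ commutes with $S_b$. This gives the required relation for $d$. In particular almost every $\tau_{b,c}$ is a symmetry.

Now apply Lemma~\ref{majority} to the connection $a\mapsto w(d)c_d(x+y)\,a\,c_d(x)^{-1}$ on $H$, whose directions are all flat. It shows that a pair satisfying the relation with error at most $\eps_0/2$ in every direction is close to a symmetry with the same $y$ and $w$. So the set of $y$ covered by symmetries is an internal subgroup. It contains almost every $c-b$, and is therefore $W$.

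A symmetry over $0$ takes values in $Z$, by $(*)$ on a set where $w$ is constant. By $(*)$ again, all derivatives of its functions $a_i$ are constant, so they are affine homomorphisms. Two distinct symmetries over the same $y$ therefore differ on half of the vertices of one side. Hence $\Gamma$ is an internal group, consisting of the clusters of approximate symmetries with sufficiently small error, and $|\Gamma|=\exp(O(n))$.

\emph{Removing $w$.} The \emph{weight} of a symmetry is the proportion of directions with $w(d)\ne1$. By Hoeffding's inequality, some $n^2$ directions estimate all weights to infinitesimal accuracy. Restricting $w$ to them maps $\Gamma$ onto a subgroup of $W\times Z^{n^2}$, which is describable by its generators. Fix a typical $b$. For a suitable infinitesimal $\iota$, consider the set of $c$ such that some symmetry over $c-b$ has estimated weight at most $\iota$. It is describable and has positive measure, so it has positive density by (T1).

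The group $\Gamma_0$ of symmetries of weight zero therefore covers a set of positive density. Such a set generates a subgroup of bounded index in boundedly many steps. As $\Gamma_0$ also covers almost every $c-b$, it covers $W$. By $(*)$, a symmetry over $0$ of weight below $1/10$ is a central constant. So $\Gamma_0$ is the internal set of symmetries of weight at most $1/20$, and it is a central extension of $W$ by $Z$.

\emph{Conclusion.} The centraliser of any element of $\Gamma_0$ is internal and contains $Z$ and almost every $\tau_{b,c}$. Thus $\Gamma_0$ is abelian, of bounded exponent. Extending the characters of $Z$, we find an internal subgroup $\Gamma_1$ of bounded index that meets $Z$ trivially. Write $\tau^y$ for its element over $y$, if there is one.

For a typical $b$, choose a set of directions $c$ of positive measure for which $\tau_{b,c}$ lies in one coset of $\Gamma_1$. For two such directions, $S_{c'}^{-1}S_c=\tau_0^{c-c'}$. By Fubini, the orbit $\{\tau_0^yz\}_y$ of a typical $z\in W\times H$ is a section over a subcoset whose image under $S_c$ does not depend on $c$. Relabelling by this section and its image makes the connection trivial on a smaller patch. So $H$ is trivial.
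\end{proof}

\begin{proof}[Proof of Lemma~\ref{flat}]
By exhaustion, it suffices to show that each $\cT'\subset\cT$ of positive measure meets a flat piece in positive measure. Write $S_d=S_d^1$. By Lemma~\ref{labels}(a), almost every hexagon closes.

We first reduce to finitely many labels. Let $\mathsf Ku(z)=\EE_d\,u(S_dz)$, where undefined values count as zero. By Lemma~\ref{indep} and \eqref{ergodic}, or directly by (T2), the points $x$ and $x+d$ are independent. So each entry of $\mathsf K$, as a matrix indexed by labels, is a Hilbert--Schmidt operator, and the range of $\mathsf K$ is separable. Put $u(x,e)=2^{-e}$ and $\mu=\mathsf Ku$. Then $\mu(z)>0$ almost everywhere on $\cT$. By Lemma~\ref{labels}(a),
\[
\mu\circ S_d^0=\mathsf K(u\circ S_d^0),\qquad \mu\circ S_d^{-1}=\mathsf K(u\circ S_d^{-1}).
\]

Choose $\theta>0$ so that, for a set of $d$ of positive measure, the set $F=\{\mu>\theta\}$ contains a label $z$ with $(z,d)\in\cT'$ above a proportion $\theta$ of the points. Note that $F$ has boundedly many labels above each point. The sets $S_d^0F$ and $S_dF$ are level sets of functions in the range of $\mathsf K$, so they lie in a separable family. Hence, for any $\eps>0$, a set of these $d$ of positive measure has $S_d^0F$ and $S_dF$ within measure $\eps$ of fixed sets $F_0$ and $F_1$.

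Take $\eps$ small in terms of $\theta$. Restrict the directions to a coset with small character averages, choose a coset $X$ by averaging, and discard the few directions with error above $\sqrt\eps$. This gives a patch on which $(F_0,F_1)$ is a section, with error at most $\sqrt\eps$, of the induced connection on finite subsets of $\NN$. It still meets $\cT'$ above a proportion $\theta/3$ of the edges. Lemma~\ref{majority} makes the section exact, and it continues to meet $\cT'$. Its size is constant by expansion.

Apply Lemma~\ref{straight} to these finite sets, with $D'$ the set of directions in which they meet $\cT'$ in positive measure. We obtain a section $s_0$ on $X$ and a set $D''$ that together meet $\cT'$, such that $s_0$ is invariant under almost every $S_b^{-1}S_c$ with $b,c\in D''$. By Lemma~\ref{labels}(a), so is $S_d^js_0$ for each $j$ and almost every $d\in D''$. By \eqref{ergodic}, two invariant sections over a coset of $W(D'')$ are equal or disjoint, so there are only countably many. We can therefore split $D''$ into countably many sets on which every $S_d^js_0$ is independent of $d$. These give flat pieces, and one of them meets $\cT'$.
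\end{proof}

\section{Proof of Lemma~\ref{rigid}}\label{sec:rigid}

We will use the regularity and equidistribution theorems for homogeneous polynomials of Hatami, Hatami and Lovett. In the ultraproduct they take the following form.

\begin{thm}[{\cite[Section 3]{HHL}}]\label{hhl}
Given finitely many bounded structured functions on $G$ and $\eps>0$, there are finitely many polynomials $P_i$, vanishing at $0$, such that each given function is within $\eps$ in $L^1$ of a function of $(P_i)$, and the following holds. For every $m$, each nonzero element $R$ of the finite group $\cR_m$ generated by the functions $P_i(c_1v_1+\dots+c_mv_m)$, with $c\in\FF_q^m$, satisfies $\EE_{v\in G^m}e(R(v))=0$.
\end{thm}

Write $v\sim v^*$ if every $R\in\cR_m$ agrees at these two tuples. The classes for $m=1$ are \emph{atoms}, and those for $m=2$ are \emph{cells}. The relation is preserved by linear changes of variables.

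A \emph{test} is a function $\theta(d)=\langle A_du,u'\rangle$, with $A_d$ as in \eqref{shift} and $u,u'$ bounded. A measure $\sigma$ has \emph{model} $w$ if $w$ is bounded and $\int\theta\,d\sigma=\EE_{d\in G}\theta(d)w(d)$ for all tests. Once the $P_i$ are fixed, we only require this for tests whose degree is at most the largest degree of a $P_i$.

Every measure $1_D\nu$ has a structured model, valid in all degrees. Indeed, $\nu$ and the uniform measure agree on structured functions, so the Radon--Nikodym theorem gives a structured $w$ that works for those. By repeated Cauchy--Schwarz in the directions $(0,1)$ and $(-c,1)$ of $G^2$, a test is orthogonal to all uniform functions. It is therefore approximated in $L^2(G)$ by combinations of polynomial phases, and by (T2) the same approximations hold in $L^2(\nu)$.

We call a probability measure on an atom \emph{$\delta$-even} if it has a model within $\delta$ in $L^1$ of the normalised indicator of the atom.

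\begin{lemma}\label{cells}
Let $v_1,\dots,v_m$ be independent. Suppose that each $v_i$ is uniform in $G$, or has a law on the atom of $v_i^*$ that has a model. Condition on $v\sim v^*$.
\begin{enumerate}[(a)]
\item This event has positive probability, and each subtuple has the analogous conditioned law. For every partition $v=(U,V,Z)$, functions of $(U,Z)$ and of $(V,Z)$ are independent given $Z$.
\item Let $v=(x,d,Z)$, where $x$ is uniform and the law of $d$ is $\delta$-even. For $c\ne c'$, the mean conditional covariance of $a(x+cd,Z)$ and $b(x+c'd,Z)$ given $Z$ is at most $\delta\|a\|_2\|b\|_2$ in modulus.
\end{enumerate}
\end{lemma}

\begin{proof}
The indicator of $v\sim v^*$ is the average of $e(R(v)-R(v^*))$ over $R\in\cR_m$. Apply Theorem~\ref{hhl} to
\[
R(U,V,Z)-R(U',V,Z)-R(U,V',Z)+R(U',V',Z).
\]
If this is not identically zero, then $e(R)$ is orthogonal to every product $a(U,Z)b(V,Z)$. To see this, remove $a$ and $b$ by Cauchy--Schwarz, replace each law by its model, and remove the models by Cauchy--Schwarz again. Otherwise $R=R(U,0,Z)+R(0,V,Z)-R(0,0,Z)$. The sum over these $R$ is a constant multiple of the product of the indicators for $(U,Z)$ and $(V,Z)$. This proves (a), the first two claims being the case of empty $Z$.

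For (b), with $Z$ fixed the average over $x$ is a combination of tests in $d$, so we may replace the law of $d$ by its model. If the model is the normalised indicator, the covariance vanishes by (a) in the variables $(x+cd,x+c'd,Z)$. The difference contributes at most $\delta\|a\|_2\|b\|_2$ by Cauchy--Schwarz, since $d$ is independent of $(x+cd,Z)$ and also of $(x+c'd,Z)$.
\end{proof}

Fix the cell of a pair $(x_*,d_*)$, and call its elements \emph{lines}. The $j$-th \emph{vertex} of a line $(x,d)$ is $v_j=x+jd$. By Lemma~\ref{cells}(a), it is uniform on its atom and independent of $d$. A direction in the atom of $d_*$ is \emph{full} if it has at least half the average number of lines. A \emph{tuple} $\phi=(\phi_j)$ consists of unimodular functions on the atoms of the vertices, and distances between tuples are measured in $L^2$ on those atoms. For a full direction $d$ and a function $b$, put
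\[
\cE_d(\phi;b)^2=\min_{|c|=1}\EE_x\Big|\prod_j\phi_j(x+jd)-c\,b(x)\Big|^2,\qquad \cE_d(\phi)=\cE_d(\phi;1),
\]
where $x$ ranges over the lines in direction $d$. In estimates of distances and errors, implied constants depend only on $r$. We take $\delta$ sufficiently small in terms of $r$.

Let $\sigma,\sigma_0$ be $\delta$-even measures on the atom of $d_*$. Call $\phi$ \emph{exact} if $\cE_d(\phi)=0$ for $\sigma_0$-almost every $d$.

\begin{lemma}\label{correct}
There is $c_0=c_0(r)>0$ such that the following hold.
\begin{enumerate}[(a)]
\item If $\cE_d(\phi)\le\rho\le3\delta$ for $\sigma_0$-almost every $d$, then $\phi$ is within $O(\rho)$ of an exact tuple.
\item There is an internal set of full directions, called \emph{regular}, of measure $1$ for both $\sigma$ and $\sigma_0$, such that $\cE_d(\phi)=0$ or $\cE_d(\phi)>c_0$ whenever $\phi$ is exact and $d$ is regular.
\item An exact tuple within $c_0$ of a constant tuple is constant.
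\end{enumerate}
\end{lemma}

\begin{proof}
If boundedly many unimodular variables $1+z_i$ have product $1$, then $|\sum z_i|=O(\sum_{i\ne l}|z_iz_l|)$. Squaring gives
\begin{equation}\label{bochner}
\sum_i\EE|z_i|^2\le\sum_{i\ne l}\Big(|\EE z_i\overline{z_l}|+O\big(\EE|z_i|^2|z_l|^2\big)\Big).
\end{equation}

Take $x$ uniform and $d_0,\dots,d_r\sim\sigma_0$, conditioned on
\[
(x,d_0,\dots,d_r)\sim\Big(x_*-\sum_{j\in J}jd_*,\ d_*,\dots,d_*\Big).
\]
For a bijection $\pi\colon\{0,\dots,r\}\to J\cup\{*\}$ with $\pi(l)=*$, let $\ell_\pi=(x+\sum_{i\ne l}\pi(i)d_i,\ d_l)$. This is a random line. It shares its $j$-th vertex with the line obtained by interchanging $*$ and $j$, and we call these two lines \emph{adjacent}. So if $u(x,d)=c(d)\prod_j\phi_j(x+jd)$ with $|c|=1$, then
\begin{equation}\label{syzygy}
\prod_\pi u(\ell_\pi)^{\operatorname{sign}\pi}=1.
\end{equation}

By Lemma~\ref{cells}(a), adjacent lines are independent given their common vertex, and the law of a line given all the directions depends only on its own direction. For two non-adjacent lines, some $d_i$ that is the direction of neither has different coefficients in them, so Lemma~\ref{cells}(b) applies. It applies in the same way to a vertex and a line not through it, and to two vertices of one line.

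(a) Choose $c(d)$ so that $\EE[u\mid d]\ge0$, and put $\cE=\|u-1\|_2$. Then $\cE^2=\EE_d\cE_d(\phi)^2$ and $\EE[u-1\mid d]=-\cE_d(\phi)^2/2$. Let $m_j=\EE[u\mid v_j]$ and $a_j=\sgn m_j$, and put $\phi_j'=\phi_j\overline{a_j}$. We have $\|a_j-1\|_2\le2\cE$, so almost every $\cE_d$ changes by $O(\cE)$. We claim that $\cE'\le\cE/2$, provided almost every $\cE_d$ is $O(\delta)$. Iterating then proves (a), since the changes are geometrically summable.

Call a function of a vertex \emph{small} if its $L^2$ norm is $O(\delta\cE)$. Let $g$ be a function of $d$, of another vertex of the same line, or of a line $\ell_\pi$ not through $v_j$. If $|g|\le2$ and $\|g\|_2=O(\cE)$, then $\EE[|g|^2\mid v_j]$ is small by Lemma~\ref{cells}. Comparing the two lines through $v_j$ by \eqref{syzygy}, we find that $1-|m_j|^2$ is small. Hence so is $\EE[|u\overline{a_j}-1|^2\mid v_j]=2-2|m_j|$.

The new normalised product is
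\[
1+z=c'(d)\,(u\overline{a_j})\prod_{i\ne j}\overline{a_i},\qquad \|c'-1\|_2=O(\cE).
\]
It follows that $\EE[|z|^2\mid v_j]$ is small. Expanding to first order and using Lemma~\ref{cells}, $\EE[z\mid v_j]$ is a constant plus a small function. It is therefore small, because $\EE z=-\cE'^2/2$.

Now apply \eqref{bochner} to \eqref{syzygy} for $\phi'$. An adjacent pair contributes $O(\delta^2\cE^2)$. Any other pair contributes $O(\EE_d\cE_d(\phi')^4+\delta\cE'^2)=O(\delta\cE'^2)$. This proves the claim.

(b) Let $d_0$ have law $\sigma$ or $\sigma_0$. Call $d$ regular if it is full and the following hold given $d_0=d$: the conditioning event has at least half its mean probability; each line in direction $d$ is uniform; and any two of them satisfy the covariance bound of Lemma~\ref{cells}(b) for all bounded functions. Almost every $d$ is regular, as one sees by choosing the worst functions for each $d$. Allowing a fixed infinitesimal error makes the set internal.

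For exact $\phi$ and regular $d$, the lines in the other directions almost surely contribute $1$ to \eqref{syzygy}, since their laws are absolutely continuous with respect to that of a random line. Applying \eqref{bochner} to the remaining $r!$ lines gives $\cE_d^2=O(\cE_d^4+\delta\cE_d^2)$, as required.

(c) Rotate so that $\EE\phi_j\ge0$, and put $\rho^2=\sum_j\|\phi_j-1\|_2^2$. Applying \eqref{bochner} to $c(d)\prod_j\phi_j(v_j)=1$ gives $\rho^2=O(\rho^3+\delta\rho^2)$, so $\rho=0$.
\end{proof}

Let $\mathcal S_Q$ be the set of $1$-bounded functions with values in $Q^{-1}\mathbb Z[i]$ that are determined by $Q$ polynomials of degree at most $Q$ vanishing at $0$. For standard $Q$, its members are describable. The next lemma finds a small witness inside any dense set of directions.

\begin{lemma}\label{dense}
Every internal set $E$ of full directions with positive density has an internal subset $T$ of size at most $n^{2r}$ with the following property. If $Q$ is standard and for each $d\in T$ there is $b_d\in\mathcal S_Q$ with $\cE_d(\phi;b_d)\le\rho$, then each $\phi_j$ is within $\rho$ of a structured function on its atom.
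\end{lemma}

\begin{proof}
Choose $r-1$ random multisets of $n^2$ elements of $G$. Let $\mu$ be the law of the sum of one uniform element $s_i$ from each. By the bounded differences inequality we can choose them so that each has vanishing nontrivial Fourier coefficients, and so that $\mu$ agrees with the uniform measure on the $rN$ sets $\{d\in E:(v-jd,d)\text{ is a line}\}$. Let $T=E\cap\operatorname{supp}\mu$.

Fix $j$, index the summands by $i\in J\setminus\{j\}$, and substitute $x\mapsto x-\sum_iis_i$. The factor $u_i$ in $\Lambda_d(u)$ then does not depend on $s_i$. Applying Cauchy--Schwarz in each $s_i$, and using the Fourier property, gives $|\EE_{d\sim\mu}\Lambda_d(u)|\le\|u_j\|_{U^{r-1}}$. As in Lemma~\ref{indep}, if $u_j$ is uniform then so is $\prod_iu_i(x+id)$, for $\mu$-almost every $d$.

Take $d\sim\mu$ and $x$ uniform, conditioned on $d\in E$ and on $(x,d)$ being a line. The vertex $v_j$ is uniform on its atom, by our choice of $\mu$ and Lemma~\ref{cells}(a) for the uniform measure on $E$. Absorb the minimising constants into $b_d$, and let $g$ be the uniform part of $\phi_j$. By the previous paragraph, $g(v_j)\overline{b_d}\prod_{i\ne j}\phi_i(v_i)$ has mean zero. The factor multiplying $g$ is within $\rho$ of $\overline{\phi_j(v_j)}$, so $\|g\|_2^2\le\rho\|g\|_2$.
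\end{proof}

We can now run the dimension argument from the introduction.

\begin{lemma}\label{cover}
Let $D$ be an internal set of full directions of positive measure, and suppose that $\sigma=\nu(\,\cdot\mid D)$ is $\delta$-even. Suppose that $Q$ is standard and that each $d\in D$ has some $b_d\in\mathcal S_Q$ with $\cE_d(\phi;b_d)\le\delta$. Then $\phi_0$ is within $O(\delta)$ of a structured function on its atom.
\end{lemma}

\begin{proof}
We take all thresholds rational and round all tuples to $n$-th roots of unity, so that every construction below is a finite computation.

\emph{Reduction to a group.} By the matrix Hoeffding inequality, some multiset of $n^{O(1)}$ elements of $D$ has an empirical measure $\sigma_0$ with the same model as $\sigma$. Let $\phi^\circ$ be the first tuple with $\cE_d(\phi^\circ;b_d)\le2\delta$ for all $d$ in this multiset. It is describable. Applying Lemma~\ref{correct}(a) to $\phi/\phi^\circ$, we find an exact $\phi'$ such that $\phi^\circ\phi'$ is within $O(\delta)$ of $\phi$. Hence there is an internal set $D'\subset D$ of regular directions, with $\sigma(D')=1$, on which
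\begin{equation}\label{good}
\cE_d(\phi^\circ\phi';b_d)=O(\delta).
\end{equation}

Let $D_0$ consist of the regular directions of the multiset at which $\cE_d(\phi')$ is below a suitable infinitesimal, so that $\sigma_0(D_0)=1$. Let $M$ be the group of tuples with $\cE_d=0$ for every $d\in D_0$, modulo constants and tuples at distance zero.

We check that $M$ is a describable internal group. Choose a standard $\rho>0$ so small that changing a tuple by $O(\rho)$ changes $\cE_d$ by less than $\delta$ for every full $d$. Consider the tuples with $\cE_d\le\rho$ for all $d\in D_0$. By Lemma~\ref{correct}(a) and (b), each is within $O(\rho)$ of an element of $M$, which we say it \emph{represents}. By (c), distinct elements of $M$ are at least $c_0$ apart. So $M$ is the set of clusters of these tuples, and products are computed by taking the nearest cluster. Clearly $\log\log|M|=O(n)$.

For full $d$, let $M_d$ be the set of elements of $M$ that have a representative with $\cE_d\le\delta$. If $d$ is regular, Lemma~\ref{correct}(b) shows that $M_d$ is the subgroup on which $\cE_d=0$.

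\emph{The fingerprint.} Put $\eta=n^{-2r}/2$ and start with $M'=M$. While some $d\in D'$ has $|M'\cap M_d|<|M'|^{1-\eta}$, add it to a list $D_1$ and replace $M'$ by $M'\cap M_d$. Each step multiplies $\log|M'|$ by at most $1-\eta$. So there are $O(n/\eta)$ steps, and $D_1$ is describable.

Let $E$ be the set of all full $d\in G$ for which $M_d$ is a subgroup and $|M'\cap M_d|\ge|M'|^{1-\eta}$. It is describable and contains $D'$, so it has positive density by (T1). Take $T\subset E$ from Lemma~\ref{dense}. The group $M''=M'\cap\bigcap_{d\in T}M_d$ satisfies
\[
|M''|\ge|M'|^{1-\eta|T|}\ge|M'|^{1/2}.
\]
By Lemma~\ref{dense}, every element of $M''$ is within $O(\delta)$ of a tuple of functions in some $\mathcal S_{Q'}$. By saturation, one standard $Q'$ works for all of them. Since they are $c_0$-separated, $|M''|\le\exp(n^{O(1)})$, and hence $|M'|\le\exp(n^{O(1)})$.

\emph{Conclusion.} List the elements of $M$ having a representative that satisfies \eqref{good}, in place of $\phi'$, for every $d\in D_1$. The list is describable, given the functions $b_d$ for $d\in D_1$. By Lemma~\ref{correct}(b), it lies in one coset of $M'$. So the class of $\phi'$ is describable. We obtain a describable tuple $\psi$ that is within $O(\delta)$ of $\phi$, up to constants, and has $\cE_d(\psi;b_d)=O(\delta)$ on $D'$.

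The set of full $d\in G$ for which some $b\in\mathcal S_Q$ satisfies this same bound on $\cE_d(\psi;b)$ is describable and contains $D'$. It has positive density by (T1), and Lemma~\ref{dense} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{rigid}]
Let $A_j\subset G$ be the structured set on which $\EE[1_{\psi_j\ne0}\mid\cB_\emptyset]=1$. On $G\times D$, the set $\{t\ne0\}$ is structured and is contained in $\{\psi_j(x+jd)\ne0\}$. By Lemma~\ref{indep} it therefore equals $\{x+jd\in A_j\text{ for all }j\}$, up to a null set.

Let $w$ be the model of $1_D\nu$, and fix a small $\delta$. Apply Theorem~\ref{hhl} to $w$ and the functions $1_{A_j}$, with sufficiently small $\eps$. By Markov's inequality, all but measure $\delta$ of $\{t\ne0\}\cap(G\times D)$ lies in cells with two properties. First, each $A_j$ fills all but a proportion $\delta^3$ of the atom of $v_j$. Second, $\nu$ conditioned on $D$ and on the atom of $d_*$ is $\delta^3$-even.

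Consider such a cell, and put $\phi_j=\sgn\psi_j$. For almost every direction in $D$, the product $\prod_j\phi_j(v_j)$ equals the structured function $\sgn t$ on all but a proportion $r\delta^3$ of the lines. Choose $Q$ large and discard a proportion $\delta^3$ of the directions. For each remaining $d$ we can then find $b_d\in\mathcal S_Q$ with $\cE_d(\phi;b_d)\le\delta$, and the measure is still $\delta$-even. By Lemma~\ref{cover}, $\sgn\psi_0(x)$ is within $O(\delta)$ of a structured function on the cell.

Summing over cells, $1_{t\ne0}\sgn\psi_0(x)$ is within $O(\sqrt\delta)$ of a structured function on $G\times D$. Since $\delta$ is arbitrary, it is structured.
\end{proof}

\subsection*{AI Use}
This paper, including its proofs, was produced by an AI system.

\end{document}
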